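\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Ranks, relations and singular spectrum]{Conjugate variables relative to a covariance map:\\ ranks, analytic relations and singular spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

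\begin{document}
\begin{abstract}
Let $\eta$ be a covariance map on a finite von Neumann algebra $B$. Dabrowski showed that $\eta$-variables with finite Fisher information relative to $\eta$ satisfy only the analytic relations of an $\eta$-semicircular system. We prove that every matrix of analytic functions has the same von Neumann rank at both. We give a necessary and sufficient condition for this, which follows from maximal entropy dimension. We also determine the relations of families that are not $\eta$-variables, and disprove the conjecture that they are those of the semicircular system. For $B=\C$ we pass from atoms to the whole singular spectrum: a nonconstant self-adjoint polynomial in variables with finite free Fisher information has an absolutely continuous law. So does a self-adjoint polynomial involving at least two members of an arbitrary free family without atoms.
\end{abstract}
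\maketitle

\section*{Introduction}

A classical random vector with finite Fisher information has a density. It therefore avoids proper analytic subsets, and its nonconstant polynomial images have densities too. One expects similar statements for Voiculescu's free Fisher information \cite{Voi98}, and for Shlyakhtenko's version relative to a subalgebra $B$ and a covariance map $\eta$ \cite{Shl00}. In the relative case the reference variable, an $\eta$-semicircular system $S$ \cite{Shl99}, has relations and kernels of its own. The question is then whether a family $X$ with finite Fisher information can have any others.

Dabrowski \cite{Dab15} built an algebra of analytic functions adapted to $\eta$. His main application, extending \cite[Lemma 37]{Dab14}, is that evaluation at $X$ is injective on this algebra if $X$ has conjugate variables and is an \emph{$\eta$-variable}, that is, satisfies the $B$-linear relations of $S$. He also records the conjecture that finite Fisher information, perhaps with more regular conjugate variables, forces $X$ to have exactly the relations of $S$. Concerning kernels in the relative setting, Lee \cite{Lee24} excluded atoms for certain polynomials of degree one when $\eta_{jj}=E_B$.

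Much more is known for $B=\C$. Maximal free entropy dimension excludes atoms of nonconstant polynomials \cite{CS16,MSW17} and analytic relations \cite{CS16}. Mai, Speicher and Yin \cite{MSY23} characterized the tuples at which all polynomial matrices have maximal rank, and \cite{ACSY} shows that free variables maximize ranks among variables with given atoms. The recent preprint \cite{AMTS26} concerns skew fields of meromorphic functions affiliated to finite algebras. It may overlap with the case $B=\C$ of our Section 2, for which we claim no priority.

Our first main result, Theorem \ref{MainRank}, holds for every $B$ and $\eta$. Under Dabrowski's hypotheses it gives
\[
\rk P(X)=\rk P(tS)
\]
for all matrices $P$ of analytic functions and small real $t\neq0$. His theorem is the case of rank zero, and we obtain in addition all dimensions of kernels and all masses of atoms. Conjugate variables can be replaced by maximal entropy dimension relative to $\eta$, and in fact by a first order condition that is necessary and sufficient. If $X$ is not an $\eta$-variable, the same condition says that $X$ maximizes all ranks on the affine space $X+\{\eta\text{-variables}\}$. This describes the relations of $X$ completely (Corollary \ref{Relations}). The conjecture fails, even with a conjugate variable that is linear in $X$ (Example \ref{Counter}).

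Our second main result, Theorem \ref{MainAC}, concerns densities when $B=\C$. Absolute continuity of polynomials was known for semicircular variables \cite{SS15}, for free atomless variables with algebraic Cauchy transforms \cite{And14}, and for sums of free atomless variables \cite{Bel08}. Assuming a dual system, Charlesworth and Shlyakhtenko \cite{CS16} showed that the law of a polynomial is not purely singular, and that it is absolutely continuous if the polynomial is homogeneous in each variable. Under finite Fisher information, Banna and Mai \cite{BM20} proved H\"older continuity of the distribution function, which leaves room for a singular continuous part. We show that there is no such part, for every self-adjoint matrix of polynomials, as soon as conjugate variables exist in $L^1$. The same method treats polynomials in arbitrary free atomless variables. Unlike Theorem \ref{MainRank}, this result is limited to polynomials and to $B=\C$. We do not know whether it extends to power series or to general $\eta$.

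There are three sections. Section 1 fixes the classes of functions and proves three lemmas, the last of which turns a formal kernel into a rank inequality. Section 2 deforms kernels to all orders and deduces the results on ranks and relations. Section 3 derives an identity on the singular spectral subspace from Poltoratski's theorem, and transports it through the free field to finite matrices.

\section{Preliminaries}

Every von Neumann algebra $N$ carries a faithful normal tracial state $\tau$, and inclusions preserve traces. We write $\cU(N)$ for the $*$-algebra of affiliated operators and $\Tr$ for the unnormalized trace on matrices over $N$. The rank $\rk a$ of a finite matrix $a$ is the trace of its range projection. It is the mass of $(0,\infty)$ for the spectral measure of $aa^*$, hence lower semicontinuous under convergence in $*$-distribution, and in particular in norm.

\subsection{Linear forms and tangent variables}
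Fix $B$ and a normal $\tau$-symmetric covariance map $\eta=(\eta_{ij})_{i,j\in I}$ with $\sup_j\|\eta_{jj}(1)\|<\infty$. The lists $(\eta_1,\dots,\eta_n)$ of \cite{Dab15} are the block diagonal case. A \emph{variable} is a family $Z=(Z_j)_{j\in I}$ in some $N\supset B$, not necessarily self-adjoint, with $\|Z\|=\sup_j\|Z_j\|<\infty$. Given a variable $X$, we put $M=W^*(B,X)$ and let $S$ be an $\eta$-semicircular system free from $M$ over $B$. Thus $S$ is $M$-valued semicircular with $E_M(S_iyS_j)=\eta_{ij}(E_B(y))$.

We recall from \cite[Sections 2.2, 2.3]{Dab15} the normal dual operator $B$-bimodule
\[
\mathcal E=B\otimes_{\sigma h}\ell^\infty(I)^*\otimes_{\sigma h}B .
\]
The elementary tensors, written $bx_jb'$, span a weak-$*$ dense subspace. The substitution $bx_jb'\mapsto bZ_jb'$ extends to a weak-$*$ continuous bimodule map $\mathcal E\to N$, linear in $Z$, of completely bounded norm at most $\|Z\|$. Let $\cL$ be any one of the following classes of \emph{linear forms}:
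\begin{itemize}
\item $\cL_\sigma$, the bounded matrices over $\mathcal E$, of arbitrary size;
\item $\cL_{eh}$, the matrices $a\,\mathrm{diag}(x_{j(\alpha)})_\alpha\,b$ with $a,b$ bounded matrices over $B$, normed by $\inf\|a\|\|b\|$;
\item $\cL_{alg}$, defined like $\cL_{eh}$ with finite matrices.
\end{itemize}
Each class is stable under bounded direct sums and under multiplication by bounded matrices over $B$. In the third case all sums and matrices are understood to be finite. We have $\|L(Z)\|\le\|L\|\|Z\|$ and $(aLb)(Z)=aL(Z)b$, and the entries of $L(Z)$ lie in the weak-$*$ closed span of the spaces $BZ_jB$.

\begin{definition}
A variable $Z$ is \emph{tangent} if $L(Z)=0$ for every $L\in\cL$ with $L(S)=0$.
\end{definition}

The tangent variables in $N$ form a complex vector space. For $\cL_\sigma$ they are the $\eta$-variables of \cite{Dab15}. The smaller classes have the advantage of more tangent variables. For instance, if $\eta_{ij}=\delta_{ij}\tau$, every variable is tangent for $\cL_{alg}$, since the spaces $BS_jB$ span orthogonal copies of $L^2(B)\otimes L^2(B)$.

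\begin{lemma}\label{Support}
Let $L\in\cL$ and let $r,c$ be bounded matrices over $M$ with $rL(S)c=0$. There is a projection $e$ with entries in $B$ such that $re=0$ and $L(Z)c=eL(Z)c$ for every tangent variable $Z$ in every $N\supset M$.
\end{lemma}
\begin{proof}
For $w\in M$, the identity $E_M(y^*wy')=E_B(y^*E_B(w)y')$ holds for $y\in BS_iB$ and $y'\in BS_jB$. By normality it holds on the weak-$*$ closed span of these spaces, and then for bounded matrices, with expectations taken entrywise. Put $g=E_B(r^*r)$ and $g'=E_B(L(S)^*gL(S))$. Then
\[
c^*g'c=E_M\big(c^*L(S)^*r^*rL(S)c\big)=0 .
\]
Let $e=1-\supp g$ and $f=1-\supp g'$, so that $fc=c$. Since $E_B$ is faithful, $ege=0$ gives $re=0$, and $fg'f=0$ gives $(1-e)L(S)f=0$. Hence $(1-e)L(Z)f=0$ for tangent $Z$. Multiply on the right by $c$.
\end{proof}

\subsection{Analytic functions}
Let $0<R\le\infty$. We denote by $\cA_R$ the class of series
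\begin{equation}\label{series}
P(Z)=P_0+\sum_{k\ge1}\gamma_kL_{k,1}(Z)\cdots L_{k,k}(Z),\qquad\|Z\|<R .
\end{equation}
Here $P_0$ is a finite rectangular matrix over $B$, the $L_{k,l}\in\cL$ have norm at most $1$, each product has the size of $P_0$, and the $\gamma_k\ge0$ satisfy $\sum_k\gamma_k\rho^k<\infty$ for all $\rho<R$. For $\cL_{alg}$ we take $R=\infty$ and finite sums, which gives the matrices of polynomials with coefficients in $B$.

A sum $\sum_\nu\gamma_\nu L_{\nu,1}\cdots L_{\nu,k}$ of products of the same length, with $\gamma=\sum_\nu\gamma_\nu<\infty$, is a single such product with coefficient $\gamma$. To see this, take direct sums over $\nu$ and compress by the unit vector $(\sqrt{\gamma_\nu/\gamma})_\nu$. In particular $\cA_R$ is stable under sums, products and formation of block matrices.

For $\cL_\sigma$, this class contains the matrices over the algebras $B_{\sigma eh}\langle X:I,R,C\rangle$ of \cite[Section 3.1]{Dab15}. Indeed, by the universal property of the $\ell^1$ sums used there, the part of degree $k$ of an element $P$ has norm at most $R^{-k}\|P\|$ in $\mathcal E^{\otimes_{ehB}k}$. Elements of this space are products of $k$ bounded matrices over $\mathcal E$, and their norm is the infimum of the products of the norms \cite{M97}. The algebra $B\langle X:\eta,R,C\rangle$ is a quotient of the previous one, compatibly with evaluation at $\eta$-variables \cite[Section 3.2]{Dab15}. So our results apply to it.

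\begin{lemma}\label{Factor}
Let $P\in\cA_R$ and $\|X\|<R$. There are $L\in\cL$, a bounded matrix $c$ over $M$, and bounded matrices $r(Y)$ over $W^*(B,Y)$, depending holomorphically on $Y$, such that
\[
P(Y)-P(X)=r(Y)\,L(Y-X)\,c
\]
for all variables $Y$ in $N\supset M$ with $\|Y\|<R$. Moreover $r\beta\in\cA_R$ for every bounded column $\beta$ over $B$.
\end{lemma}
\begin{proof}
Fix $\|X\|<\theta<R$. Let $L=\bigoplus_{l\le k}L_{k,l}$, and let $r$ and $c$ be the block row and the block column with blocks
\begin{align*}
r_{k,l}(Y)&=k\gamma_k\theta^{k-l}L_{k,1}(Y)\cdots L_{k,l-1}(Y),\\
c_{k,l}&=k^{-1}\theta^{l-k}L_{k,l+1}(X)\cdots L_{k,k}(X).
\end{align*}
The formula is a telescoping sum. We have $\sum\|c_{k,l}\|^2\le(1-\|X\|^2/\theta^2)^{-1}\sum_kk^{-2}$. For $\rho<R$,
\[
\sum_{l\le k}k\gamma_k\theta^{k-l}\rho^{l-1}\le\sum_kk^2\gamma_k\max(\theta,\rho)^{k-1}<\infty .
\]
This gives the assertions on $r$, and on $r\beta$ after grouping terms of equal degree.
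\end{proof}

We write
\[
\partial P(X)=\frac{d}{dt}\Big|_{t=0}P(X+tS)=r(X)L(S)c
\]
for the free difference quotient relative to $\eta$. Its entries belong to the $L^2$-closed span of the spaces $MS_jM$.

\subsection{Ranks in holomorphic families}
If $F$ is holomorphic with values in a finite von Neumann algebra, then $\Tr\log|F|$ is subharmonic, the constant $-\infty$ being allowed \cite{Br86}. Indeed, it is the decreasing limit of $\frac12\Tr\log(F^*F+\epsilon)$, and
\[
\partial_t\partial_{\bar t}\Tr\log(F^*F+\epsilon)=\epsilon\Tr\big((F^*F+\epsilon)^{-1}F'^*(FF^*+\epsilon)^{-1}F'\big)\ge0 .
\]

\begin{lemma}\label{Formal}
Let $\Omega\subset\C$ be a connected open neighbourhood of $0$, and let $A:\Omega\to M_{m,m'}(N)$ be holomorphic. Suppose that $v(t)=\sum v_it^i\in M_m(\cU(N))[[t]]$ satisfies $v(t)A(t)=0$ as a formal series, and that $v_0=q$ is a projection. Then $\rk A(t)\le m-\Tr q$ for all $t\in\Omega$.
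\end{lemma}
\begin{proof}
Suppose that $\rk A(t_1)>m-\Tr q+2\epsilon$ with $\epsilon>0$. Choose a spectral projection $f$ of $|A(t_1)|$, bounded away from $0$, with $\Tr f>m-\Tr q+2\epsilon$. There is a bounded $b=fb$ with $bA(t_1)f=f$. Consider $F(t)=bA(t)f$ and $\phi(t)=\Tr\log|F(t)|$, computed in $fM_{m'}(N)f$. Then $\phi$ is subharmonic and $\phi(t_1)=0$.

Intersecting $q$ with large spectral projections of the $v_iv_i^*$, we find a projection $g\le q$ with $\Tr g>\Tr q-\epsilon$ such that every $gv_i$ is bounded. Fix $k\geq1$, and put $w(t)=\sum_{i<k}gv_it^i$ and $u(t)=1-g+w(t)$. In norm, $wA=O(|t|^k)$ and $u=1+O(|t|)$. Hence
\[
A(t)=u(t)^{-1}(1-g)A(t)+O(|t|^k).
\]
So $F(t)$ is within $C_k|t|^k$ of an operator of rank at most $m-\Tr g<\Tr f-\epsilon$. The spectral measure of $|F(t)|$ therefore gives mass at least $\epsilon$ to $[0,C_k|t|^k]$, and
\[
\phi(t)\le C_k'+\epsilon k\log|t|\qquad\text{near }0 .
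\]
Since $\phi\not\equiv-\infty$, the quantity $\max_{|t|=s}\phi(t)$ is a finite convex function of $\log s$ for small $s$. It is thus bounded below by an affine function of $\log s$. This is a contradiction for large $k$.
\end{proof}

\section{Ranks of analytic functions relative to a covariance map}

\subsection{Generic variables}

\begin{definition}
A variable $X$ with $\|X\|<R$ is \emph{generic} if
\[
q\,\partial P(X)\,p=0\qquad\text{for every }P\in\cA_R,
\]
where $p$ and $q$ are the projections onto $\ker P(X)$ and $\ker P(X)^*$.
\end{definition}

Classically, this says that the gradient of a function vanishes almost surely on its zero set. We first check it under entropy assumptions. Let $E_t$ be the conditional expectation onto $W^*(B,X+tS)$, and consider the condition
\begin{equation}\label{delta}
\liminf_{t\downarrow0}\|E_t(S_j)\|_2=0\qquad\text{for every }j\in I .
\end{equation}
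For self-adjoint $X$, the Fisher information of $X+\sqrt sS$ relative to $\eta$ is
\[
\Phi(s)=s^{-1}\sum_j\|E_{\sqrt s}(S_j)\|_2^2,
\]
see \cite{Shl00,Lee24}. Thus \eqref{delta} follows from $\liminf_{s\downarrow0} s\Phi(s)=0$, which is what we mean by maximal entropy dimension. In the scalar case this is the condition $\delta^\star(X)=n$ of \cite{CoS05}. It holds under finite entropy, since $\Phi$ is then integrable at $0$. The next proof adapts an argument of Connes and Shlyakhtenko \cite{CoS05}, see also \cite{CS16}.

\begin{lemma}\label{Entropy}
If $\|X\|<R$ and \eqref{delta} holds, then $X$ is generic.
\end{lemma}
\begin{proof}
Let $h_t=(P(X+tS)-P(X))/t$, which tends to $h=\partial P(X)$ in norm. The equality $E_t(qP(X+tS))p=E_t(q)P(X+tS)p$ reads
\[
E_t(qh_t)p=E_t(q)h_tp .
\]
For $y\in M$ we have $\|E_t(y)-y\|_2\to0$, as one sees first for $*$-polynomials in $B$ and $X$. Therefore $E_t(qh)p\to qhp$ in $L^2$.

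Fix $j$, and let $t\to0$ along a sequence with $\|E_t(S_j)\|_2\to0$. For $y,y'\in M$,
\[
E_t(yS_jy')=E_t(y)E_t(S_j)E_t(y')+o(1)\longrightarrow0\quad\text{in }L^2 .
\]
If $w$ is a matrix with entries in the span of $MS_jM$, it follows that $\langle qhp,w\rangle=\lim\langle qh,E_t(wp)\rangle=0$. This holds for every $j$, and the entries of $qhp$ lie in the closed span of these spaces. So $qhp=0$.
\end{proof}

As in \cite{Shl00,Dab15}, \emph{conjugate variables} of a self-adjoint $X$ relative to $\eta$ are elements $\xi_j\in L^1(M)$ with $\tau(\xi_jF(X))=\tau(S_j\,\partial F(X))$ for all polynomials $F$ with coefficients in $B$. The following facts are standard.

\begin{lemma}\label{Conj}
Condition \eqref{delta} holds if $X$ is self-adjoint and has conjugate variables. It also holds for $X+sS$, for every variable $X$ and every real $s\ne0$.
\end{lemma}
\begin{proof}
Let $F$ be a monomial. The Wick formula expresses $E_M(F(X+tS))$ as a sum over noncrossing pairings of some of the letters of $F$. Each outermost pair, together with what it encloses, contributes an element of $B$. So the sum is $G(X)$, where $G$ is a polynomial whose letters are those neither paired nor enclosed. In $\tau(S_jF(X+tS))$, the first $S_j$ is paired with exactly one such letter. Hence
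\[
\tau(S_jF(X+tS))=t\,\tau(S_j\partial G(X))=t\,\tau(\xi_jG(X))=t\,\tau(\xi_jF(X+tS)).
\]
Thus $E_t(S_j)=tE_t(\xi_j)$, and $\|E_t(S_j)\|_2^2\le t\|\xi_j\|_1\|S_j\|$.

For the second claim, let $S'$ be a further free copy of $S$. The systems $sS+tS'$ and $sS'-tS$ are free over $M$. The expectation of $S'_j$ onto $W^*(M,sS+tS')$, an algebra containing $B$ and $X+sS+tS'$, is therefore $t(s^2+t^2)^{-1}(sS_j+tS_j')$. This tends to $0$ with $t$.
\end{proof}

There is also a criterion involving only linear forms. It is an operator-valued version of the condition $\Delta(X)=n$ of \cite{CoS05,MSY23}. Let $e_B$ be the Jones projection on $L^2(M)$, acting diagonally on matrices.

\begin{proposition}\label{Cycles}
Let $\|X\|<R$. Suppose that for all $L\in\cL$ and all bounded matrices $r,c$ over $M$,
\[
r\,[e_B,L(X)]\,c=0\quad\Longrightarrow\quad rL(S)c=0 .
\]
Then $X$ is generic. For $\cL_{alg}$ the converse holds.
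\end{proposition}
\begin{proof}
In the notation of Lemma \ref{Factor}, the Leibniz rule gives
\[
0=q[e_B,P(X)]p=qr(X)[e_B,L(X)]cp .
\]
This proves the first claim. Conversely, let $r[e_B,L(X)]c=0$ with finite matrices. Put $u=(rL(X)\ \ {-r})$ and $w=\binom{c}{L(X)c}$, so that $ue_Bw=0$. Multiplying by $w^*e_B$ gives $uE_B(ww^*)=0$. Hence $e=\supp E_B(ww^*)$ satisfies $ue=0$ and $ew=w$. For $P=(L\ \ {-1})e$ we get $rP(X)=0$ and $P(X)w=0$. If $X$ is generic, then $0=r\,\partial P(X)\,w=rL(S)c$.
\end{proof}

\subsection{Deformation of kernels}
We now pass from the first order to all orders. The proof adjoins to $P$ slices of its difference quotient, similar to the partial evaluations of \cite{Dab15} and the reduction operators of \cite{MSW17}. A power series has no degree that could decrease, so the induction is on the order of vanishing, for all $P$ at once.

\begin{proposition}\label{Lift}
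Let $X$ be generic and let $Z$ be a tangent variable in $N\supset M$. Let $P\in\cA_R$ have $m$ rows, and let $q$ be the projection onto $\ker P(X)^*$. There is $v(t)\in M_m(\cU(N))[[t]]$ with $v(0)=q$ and $v(t)P(X+tZ)=0$.
\end{proposition}
\begin{proof}
Put $a=P(X)$ and $h(t)=P(X+tZ)-a$, and let $p$ be the projection onto $\ker a$. Let $a^+$ be the partial inverse of $a$ over $\cU(M)$, so that $aa^+=1-q$, $a^+a=1-p$ and $a^+q=0$. Define the formal series
\[
v_P=q(1+ha^+)^{-1}.
\]
Then $v_P(0)=q$ and $v_Pq=q$. From $a+h=(1+ha^+)a+hp$ and $qa=0$ we obtain
\begin{equation}\label{schur}
v_P\,P(X+tZ)=v_P\,hp .
\end{equation}
Take $r,L,c$ from Lemma \ref{Factor}. Genericity says that $qr(X)L(S)cp=0$. Lemma \ref{Support}, applied to $qr(X)$ and $cp$, gives a projection $e$ over $B$ with
\begin{equation}\label{proj}
qr(X)e=0,\qquad hp=t\,r(X+tZ)\,e\,L(Z)cp .
\end{equation}

We show by induction on $k$ that $v_PP(X+tZ)\equiv0\pmod{t^k}$ for \emph{every} $P\in\cA_R$. For $k=1$ this is $qa=0$. Assume it for $k$, and fix $P$. Let $Q$ be any column of $re$, and let $P'=(P\ \ Q)$. By Lemma \ref{Factor}, $P'\in\cA_R$. By \eqref{proj}, $qQ(X)=0$, so $P'$ has the same projection $q$ as $P$. The induction hypothesis for $P'$ gives
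\[
v_{P'}(a+h)\equiv0,\qquad v_{P'}Q(X+tZ)\equiv0\pmod{t^k}.
\]
Multiply the first congruence on the right by $a^+$ and add $v_{P'}q=q$. This gives $v_{P'}(1+ha^+)\equiv q$, that is, $v_{P'}\equiv v_P$. The second congruence becomes $v_PQ(X+tZ)\equiv0\pmod{t^k}$.

Write $v_P=\sum v_it^i$ and $d=(1+\sum_{i<k}v_iv_i^*)^{-1}$, so that $dv_i$ is bounded for $i<k$. The first $k$ coefficients of $dv_P\,r(X+tZ)e$ are bounded matrices all of whose columns vanish, so they are zero. By \eqref{proj}, $dv_Php\equiv0\pmod{t^{k+1}}$. Since $d$ is invertible over $\cU(N)$, \eqref{schur} completes the induction.
\end{proof}

We can now prove the first main result. It holds for each of the three classes $\cL$.

\begin{theorem}\label{MainRank}
For a variable $X$ with $\|X\|<R$, the following are equivalent.
\begin{enumerate}
\item $X$ is generic.
\item $\rk P(X+Z)\le\rk P(X)$ for all $P\in\cA_R$ and all tangent variables $Z$, in any $N\supset M$, with $\|X+Z\|<R$.
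\item $\rk P(X+tS)=\rk P(X)$ for all $P\in\cA_R$ and all real $t$ with $\|X+tS\|<R$.
\end{enumerate}
These conditions follow from \eqref{delta}. In particular they hold if $X$ is self-adjoint with conjugate variables relative to $\eta$ in $L^1$.

Moreover, for any real $s\neq0$ with $\|sS\|<R$, one has
\[
\rk P(X)=\rk P(sS)\qquad\text{for all }P\in\cA_R
\]
if and only if $X$ is generic and tangent.
\end{theorem}
\begin{proof}
$(1)\Rightarrow(2)$. Apply Proposition \ref{Lift} and Lemma \ref{Formal} to $A(t)=P(X+tZ)$ on the convex set $\{t\in\C:\|X+tZ\|<R\}$. This set contains $0$ and $1$, and $m-\Tr q=\rk P(X)$.

$(2)\Rightarrow(3)$. Let $t\ne0$. Taking $Z=tS$ gives one inequality. The variable $X+tS$ is generic by Lemmas \ref{Entropy} and \ref{Conj}, so it satisfies (2). Taking $Z=-tS$ there gives the other inequality.

$(3)\Rightarrow(1)$. As $t\downarrow0$ we have, in norm,
\[
(1-q+t^{-1/2}q)\,P(X+tS)\,(1-p+t^{-1/2}p)\longrightarrow P(X)+q\,\partial P(X)\,p .
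\]
The left side has rank $\rk P(X)$, and the limit has rank $\rk P(X)+\rk(q\,\partial P(X)\,p)$. By lower semicontinuity, $q\,\partial P(X)\,p=0$.

The sufficient conditions are Lemmas \ref{Entropy} and \ref{Conj}, which also show that $sS$ is generic. If $X$ is generic and tangent, apply (2) at $X$ and at $sS$ with $Z=\pm(sS-X)$ to get equality of ranks. Conversely, suppose that the ranks agree. Taking for $P$ the entries of linear forms shows that $X$ is tangent. Given $Z$ as in (2), realize $S$ free from $N$ over $B$. Then $X+Z-sS$ is tangent, so $\rk P(X+Z)\le\rk P(sS)=\rk P(X)$. Thus $X$ satisfies (2).
\end{proof}

Applied to $P-\lambda$, the last statement shows that $P(X)$ and $P(sS)$ have the same eigenvalues, with eigenspaces of the same dimension.

\subsection{The relations of a generic variable}
The case of rank zero reads as follows.

\begin{corollary}\label{Relations}
Let $X$ be generic and $P\in\cA_R$. Then $P(X)=0$ if and only if $P(X+Z)=0$ for all tangent $Z$ with $\|X+Z\|<R$. The relations of $X$ in $\cA_R$ are exactly those of $sS$, for $s$ as in Theorem \ref{MainRank}, if and only if $X$ is tangent.
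\end{corollary}

This contains the injectivity theorem of \cite[Section 3.3]{Dab15}. Indeed, if $X$ is a generic $\eta$-variable and $P(X)=0$, then $P$ vanishes at every small $\eta$-variable. Evaluate it at $(k+1)\times(k+1)$ matrices having small multiples of free semicircular systems $S^{(1)},\dots,S^{(k)}$ on the superdiagonal. The corner entry shows that the coefficient $P_w$ of each monomial $w$ of length $k$ satisfies $P_w\#(S^{(1)},\dots,S^{(k)})=0$. This means that $P=0$ in $B\langle X:\eta,R,B\rangle$.

By the corollary, the conjecture recalled in the introduction asks whether conjugate variables force tangency. They do not.

\begin{example}\label{Counter}
Let $B=M_2(\C)$, $|I|=1$ and $\eta=\mathrm{id}_B$. Let $s$ be a standard semicircular element, and let $y$ be a self-adjoint unitary of trace zero, free from $s$. Put
\[
X=1\otimes s+\mathrm{diag}(1,-1)\otimes y,\qquad\pi(x)=\tfrac12\sum_{k,l}e_{kl}\,x\,e_{lk}.
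\]
The two summands of $X$ are free over $B$, and the first is $\eta$-semicircular. By the Wick formula, $X$ has the conjugate variable $E_M(1\otimes s)$. Since $\pi(X)=1\otimes s$, this conjugate variable equals $\pi(X)$. It is bounded, semicircular and linear in $X$. Also $E_B(X)=0$.

The polynomial $x-\pi(x)$ vanishes at every multiple of $S$, but not at $X$. The polynomial $(x-\pi(x))^2-1$ vanishes at $X$, but equals $-1$ in $B\langle X:\eta,R,B\rangle$. So neither set of relations contains the other. In particular, the first assertion of the final theorem of \cite{Dab15}, an inclusion of kernels, does not hold as stated there, without the hypothesis that $X$ is an $\eta$-variable.
\end{example}

\section{Singular spectrum in the scalar case}

From now on $B=\C$, $I=\{1,\dots,n\}$, $\eta_{ij}=\delta_{ij}$, and $X$ is self-adjoint. We write $\C\langle x\rangle=\C\langle x_1,\dots,x_n\rangle$ and fix $P=P^*\in M_m(\C\langle x\rangle)$. Let $a=P(X)$, let $\mu$ be its spectral measure for $\Tr$, and identify $A=W^*(a)$ with $L^\infty(\mu)$. Let $z\in A$ be the projection such that $z\mu$ is the part of $\mu$ singular to Lebesgue measure.

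\subsection{An identity on the singular subspace}
For $\varphi\in L^1(\mu)$ put $G_\varphi(\zeta)=\int(\zeta-\lambda)^{-1}\varphi(\lambda)\,d\mu(\lambda)$. For $z\mu$-almost every $\lambda$, as $\epsilon\downarrow0$,
\begin{equation}\label{polt}
|G_1(\lambda+i\epsilon)|\to\infty,\qquad\frac{G_\varphi(\lambda+i\epsilon)}{G_1(\lambda+i\epsilon)}\to\varphi(\lambda).
\end{equation}
The first limit is classical, and the second is Poltoratski's theorem \cite{Pol94,JL04}.

Let $\delta:\C\langle x\rangle\to\C\langle x\rangle\otimes\C\langle x\rangle$ be a derivation for the outer bimodule structure. Applying it entrywise, write
\[
\delta P=\sum_{\alpha=1}^kr_\alpha\otimes c_\alpha
\]
with polynomial columns $r_\alpha$ and rows $c_\alpha$ of length $m$. We use the same letters for their values at $X$. For the free difference quotients and $m=l=1$, the next identity appears in \cite{CS16}, under the assumption of a dual system and with a different proof.

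\begin{lemma}\label{Singular}
Suppose that there is $\xi\in L^1(M)$ with $(\tau\otimes\tau)(\delta Q(X))=\tau(\xi Q(X))$ for all $Q\in\C\langle x\rangle$. Then
\begin{equation}\label{flat}
\sum_\alpha c_\alpha\,z\,a^l\,r_\alpha=0\qquad\text{for all }l\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $u$ be a polynomial row and $v$ a polynomial column, and put $R_\zeta=(\zeta-a)^{-1}$. Apply the hypothesis to each $uP^lv$, and sum the Neumann series for large $|\zeta|$. The terms in which $\delta$ falls on $u$ or on $v$ contain a single resolvent, and so does $\tau(\xi uR_\zeta v)$. Hence there is $w\in L^1(M_m(M))$ with
\[
\sum_\alpha\tau(uR_\zeta r_\alpha)\,\tau(c_\alpha R_\zeta v)=\Tr(R_\zeta w).
\]
In other words $\sum_\alpha G_{E_A(r_\alpha u)}G_{E_A(vc_\alpha)}=G_{E_A(w)}$, and this extends analytically to the upper half plane. Divide by $G_1^2$ and use \eqref{polt} to get
\[
z\sum_\alpha E_A(vc_\alpha)E_A(r_\alpha u)=0 .
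\]
Stack the $r_\alpha$ into a column $r$, and the $c_\alpha$ into a row $c$. Consider the elements $g=(E_A(r_\alpha r_\beta^*))_{\alpha,\beta}$ and $g'=(E_A(c_\alpha^*c_\beta))_{\alpha,\beta}$ of $M_k(A)$. The choices $u=r_\gamma^*$ and $v=c_\beta^*$ give $zg'g=0$, hence $z\supp(g')\supp(g)=0$. By faithfulness of $E_A$, we have $r=\supp(g)r$ and $c=c\supp(g')$. Since $za^l$ is central in $M_k(A)$, it follows that $c\,za^l\,r=0$.
\end{proof}

\subsection{Passing to the free field}
Let $\cF$ be the free skew field on $x_1,\dots,x_n$. We use two known facts.

\smallskip\noindent\textbf{(F1)} Elements of $\cF$ are represented by rational expressions, and finitely many such expressions have a common point of definition in some $M_d(\C)^n$. A polynomial identity among them holds in $\cF$ if and only if it holds at every matrix tuple, of every size, at which they are all defined \cite{Am66,KV12}.

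\smallskip\noindent\textbf{(F2)} Evaluation at $X$ extends to an isomorphism of $\cF$ onto the division closure $\cD$ of $\C\langle X\rangle$ in $\cU(M)$ if and only if $\rk Q(X)$ equals the inner rank of $Q$ for every square polynomial matrix $Q$. This holds when the $X_j$ are free and have no atoms \cite[Theorem 1.1 and Section 6]{MSY23}.

\smallskip
The isomorphism in (F2) exists for $S$. By Theorem \ref{MainRank} for $\cL_{alg}$, it therefore exists for every $X$ with conjugate variables in $L^1$. We assume in this subsection that it exists.

The skew field $\cD$ is $*$-closed. The range projection of a matrix over $\cD$ has entries in $\cD$ and integer trace. Indeed, let $V$ consist of a maximal right $\cD$-independent set of its columns. Then $V^*V$ is injective on columns over $\cD$, hence invertible over $\cD$, and the projection is $V(V^*V)^{-1}V^*$.

The projection $z$ is only a Borel function of $a$. The key step is to replace it in \eqref{flat} by a rational function of $X$. This is an instance of the algebraic principle of linear disjointness for centralizers.

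\begin{lemma}\label{Rational}
There is a projection $\tilde z\in M_m(\cD)$ with $\tilde z\ge z$ and $[\tilde z,a]=0$, having the following property. If finitely many rows $c_\alpha$ and columns $r_\alpha$ over $\cD$ satisfy \eqref{flat}, then they satisfy \eqref{flat} with $\tilde z$ in place of $z$.
\end{lemma}
\begin{proof}
Let $K$ be the commutant of $a$ in $M_m(\cD)$, a $*$-algebra. If $y=y^*\in K$, the bounded operator $(y+i)^{-1}$ commutes with $a$, hence with $z$. So $z$ commutes with $K$, and
\[
\cJ=\{y\in K:yz=0\}
\]
is a two-sided $*$-ideal of $K$. Choose $y_0\in\cJ$ of maximal rank, and let $\tilde z\in K$ be the projection onto $\ker y_0$. Then $z\le\tilde z$. For $y\in\cJ$, the element $y_0^*y_0+y^*y$ of $\cJ$ has kernel $\ker y_0\cap\ker y$. Maximality thus gives $\cJ\tilde z=0$. As $1-\tilde z\in\cJ$, we get $(1-\tilde z)K\tilde z=0$. Taking adjoints, we see that $\tilde z$ is central in $K$.

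Form $r$ and $c$ as in Lemma \ref{Singular}, and let $a$, $z$, $\tilde z$ act diagonally. Let $e$ and $f$ be the range projections of
\[
(r\ \ ar\ \cdots\ a^Nr)\qquad\text{and}\qquad(c^*\ \ ac^*\ \cdots\ a^Nc^*).
\]
Their traces are integers at most $km$, so they do not depend on $N$ for large $N$. Their ranges are then invariant under the self-adjoint operator $a$, whence $e,f\in M_k(K)$.

By \eqref{flat}, $ca^iza^jr=0$ for all $i,j$. So $fez=fze=0$, that is, $fe\in M_k(\cJ)$. Hence $f\tilde ze=fe\tilde z=0$, and $c\,\tilde za^lr=cf\,\tilde z\,ea^lr=0$.
\end{proof}

\subsection{Absolute continuity}
For finite matrices, \eqref{flat} says that certain eigenvalues are stationary. This gives the second main result.

\begin{theorem}\label{MainAC}
Let $X_1,\dots,X_n$ be self-adjoint elements of a finite von Neumann algebra.
\begin{enumerate}
\item Suppose that $X$ has conjugate variables in $L^1$, for instance finite free Fisher information. Then for every $P=P^*\in M_m(\C\langle x\rangle)$, the spectral measure of $P(X)$ has no singular continuous part. Its atoms lie at eigenvalues of $P(0)$ and have the same masses as for $P(S)$. If $m=1$ and $P$ is not constant, the law of $P(X)$ is absolutely continuous.
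\item Suppose that the $X_j$ are free and have no atoms. If $P=P^*\in\C\langle x\rangle$ belongs to none of the algebras $\C[x_j]$, then the law of $P(X)$ is absolutely continuous.
\end{enumerate}
\end{theorem}
\begin{proof}
In both cases $\cF\simeq\cD$, so Lemma \ref{Rational} applies. We write $\tr$ for the trace of complex matrices.

(1) Lemma \ref{Singular} applies to each free difference quotient $\delta=\partial_j$, given by $\partial_jx_i=\delta_{ij}1\otimes1$. Let $\Pi$ be a matrix of rational expressions representing $\tilde z$, and let $\Omega_d\subset M_d(\C)^n$ be its domain. Fix $d$ with $\Omega_d\ne\emptyset$. This set is Zariski open, hence connected and dense. By Lemma \ref{Rational} and (F1), on $\Omega_d$ we have
\[
\Pi^2=\Pi,\qquad[\Pi,P]=0,\qquad\sum_\alpha c_\alpha\Pi P^lr_\alpha=0\quad(l\ge0),
\]
the last identity holding for each $\partial_j$. Differentiate at $Y\in\Omega_d$ by moving $Y_j$ in a direction $W$. Then $\dot P=\sum_\alpha r_\alpha Wc_\alpha$. Moreover $\dot\Pi$ is off-diagonal with respect to $\Pi$, so $\tr(\dot\Pi P^l)=0$. Thus $\tr\Pi$ has zero derivative, and the derivative of $\tr(\Pi P^{l+1})$ is
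\[
(l+1)\tr\Big(W\sum_\alpha c_\alpha\Pi P^lr_\alpha\Big)=0 .
\]
The eigenvalues of $P(Y)$ on the range of $\Pi(Y)$ are therefore independent of $Y\in\Omega_d$. If $\lambda$ is one of them, $\det(P(Y)-\lambda)$ vanishes on $\Omega_d$, hence at $Y=0$. So $\lambda$ is a root of the characteristic polynomial $\chi$ of $P(0)\in M_m(\C)$.

For Hermitian tuples $Y\in\Omega_d$, the matrix $P(Y)$ is diagonalizable, so $\chi(P(Y))\Pi(Y)=0$. Hermitian tuples are Zariski dense, so this holds on all of $\Omega_d$, for every $d$. By (F1), $\chi(a)\tilde z=0$, and hence $\chi(a)z=0$. The singular part of $\mu$ is thus carried by the roots of $\chi$.

The mass at $\lambda$ is $m-\rk(P(X)-\lambda)$, which is the same as for $S$ by Theorem \ref{MainRank}. If $m=1$ and $P$ is not constant, then $P(X)-\lambda$ is invertible in $\cD$, so there is no atom.

(2) We use Voiculescu's liberation derivations \cite{Voi99},
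\[
\delta_j(x_i)=\delta_{ij}(x_j\otimes1-1\otimes x_j).
\]
They satisfy the hypothesis of Lemma \ref{Singular} with $\xi=0$. Indeed, $\C\langle x\rangle$ is spanned by $1$ and the alternating products $w_1\cdots w_s$ of one-variable polynomials centered at $X$. The image of such a product under $\delta_j$ is a signed sum of tensors $w_1\cdots w_i\otimes w_{i+1}\cdots w_s$. By freeness, each of these has a leg of trace zero.

Suppose that $z\ne0$. The only nonzero projection in $\cD$ is $1$, so $\tilde z=1$. Hence $\sum_\alpha c_\alpha P^lr_\alpha=0$ in $\C\langle x\rangle$, for all $l$ and each $\delta_j$. When a matrix $Y_j$ moves in the direction $[Y_j,W]$, we have $\dot P=\sum_\alpha r_\alpha Wc_\alpha$. As in (1), $\tr P(Y)^l$ is therefore unchanged when the $Y_j$ are conjugated separately by unitaries.

Let $\bar P$ be the commutative polynomial defined by $P$. Take diagonal $2\times2$ matrices and exchange the two entries of $Y_i$. The invariance shows that $\bar P^{\,l}$ is the sum of a function of $y_i$ and a function of the other variables. For $l=1,2$ this gives
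\[
\frac{\partial\bar P}{\partial y_i}\,\frac{\partial\bar P}{\partial y_j}=0\qquad(i\ne j).
\]
So $\bar P$ depends on at most one variable, say $y_1$. Diagonalizing each $Y_j$ separately, we get $\tr P(Y)^2=\tr\bar P(Y_1)^2$ for all Hermitian tuples $Y$. For fixed $Y_1$, the polynomial map $(Y_2,\dots,Y_n)\mapsto P(Y)$ on Hermitian tuples is thus bounded, hence constant. This holds in every size, so $P\in\C[x_1]$, contrary to the hypothesis.
\end{proof}

By (2), every nonconstant self-adjoint polynomial in free variables with absolutely continuous laws has an absolutely continuous law, the one-variable case being elementary. In (1), conjugate variables cannot be replaced by finite entropy, in contrast with Theorem \ref{MainRank}: take $n=1$, $P=x_1$ and a singular law of finite logarithmic energy. In (2), the absence of atoms cannot be dropped, since $X_1X_2X_1$ has a kernel whenever $X_1$ does.

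\end{document}
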